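# The Chevalley–Shephard–Todd theorem for quantum polynomial rings, and the classification of noncommutative reflection groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Kirkman, Kuzmanovich and Zhang that the fixed ring of a quantum polynomial ring under a finite group has finite global dimension if and only if the group is generated by quasi-reflections. We also prove this for a large class of non-Koszul Artin–Schelter regular algebras. For Cohen–Macaulay regular domains generated in degree one, we classify the groups generated by reflections: they are the products of complex reflection groups and mystic reflection groups. For the same algebras we classify the dual reflection groups. All of them come from set-theoretic solutions of the Yang–Baxter equation.

## 1. Introduction

The field $k$ is algebraically closed of characteristic zero. *Regular* means noetherian, connected graded and Artin–Schelter regular. For a regular algebra $A$ we write $H_A(t)$ for the Hilbert series, $n=\operatorname{GKdim}A$ and $V=A_1$.

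A *quantum polynomial ring* is a regular domain of global dimension $n$ with $H_A=(1-t)^{-n}$. The algebra $A$ is *Cohen–Macaulay* (CM) if
$$\min\{i:\operatorname{Ext}^i_A(M,A)\ne0\}=n-\operatorname{GKdim}M$$
for all finitely generated graded modules $M\neq0$. We call $A$ **admissible** if it is a CM regular domain generated in degree one. Every known regular algebra generated in degree one is admissible.

For a graded automorphism $g$ of finite order, put $\operatorname{Tr}(g,t)=\sum_j\operatorname{tr}(g|A_j)t^j$. Following [KKZ1], $g$ is a **quasi-reflection** if this function has a pole of order $n-1$ at $t=1$. We call $g$ a **reflection** if it satisfies the exact classical formula
$$\operatorname{Tr}(g,t)=H_A(t)\,\frac{1-t}{1-\lambda t}\qquad\text{for some }\lambda\ne1.$$
For quantum polynomial rings the two notions coincide.

### Previous results

Kirkman, Kuzmanovich and Zhang conjectured in 2008 that, for a quantum polynomial ring $A$, the fixed ring $A^G$ has finite global dimension exactly when $G$ is generated by quasi-reflections [KKZ2, Conjecture 0.2]. The conjecture is stated for general regular algebras in [Ki, §1].

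It was proved for skew polynomial rings, and for abelian groups acting on quantum polynomial rings [KKZ2, Theorems 0.1 and 0.3]. In general, regularity of $A^G$ was known to force $G$ to contain a quasi-reflection [KKZ1, Theorem 2.4].

Skew polynomial rings have one family of non-classical reflection groups [KKZ2, BB1, BB2]. For $m$ even and $p\mid m$, the *mystic reflection group* $\mu(G(m,p,r))$ consists of the monomial $r\times r$ matrices whose nonzero entries are $m$-th roots of unity and whose determinant is an $(m/p)$-th root of unity. It acts on the algebra $S_{-1}(k^r)$ of pairwise anticommuting variables. Bazlov, Berenstein, Jones-Healey and McGaw [BBJM] showed that its braided Cherednik algebra is a cocycle twist of the rational Cherednik algebra of $G(m,p,r)$. It was not known whether other regular algebras have further kinds of reflection groups.

A finite group $\Gamma$ is a *dual reflection group* for $A$ if there is a grading $A=\bigoplus_{\gamma\in\Gamma}A^{(\gamma)}$, compatible with degree, with all components nonzero and $A^{(1)}$ regular [KKZ3]. Buzaglo and Rogalski classified the nonabelian ones in dimension three [BR]. Crawford [Cr], building on Dehornoy [De], constructed dual reflection groups from every finite involutive nondegenerate solution of the Yang–Baxter equation.

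### New results

**Theorem A.** *Let $G$ be a finite group of graded automorphisms of a regular domain $A$.*

1. *If $A^G$ has finite global dimension, then $G$ is generated by quasi-reflections.*
2. *The converse holds if $A$ is a quantum polynomial ring.*
3. *The converse also holds if $A$ is admissible and every pole of $H_A$ other than $1$ is a root of unity of prime-power order. In this case every quasi-reflection is a reflection.*

Parts (1) and (2) prove [KKZ2, Conjecture 0.2] as stated, with no CM hypothesis. Part (3) applies, for example, when $H_A=\prod_i(1-t^{w_i})^{-1}$ with all $w_i\le5$.

The next theorem is the analogue of the Shephard–Todd classification.

**Theorem B.** *Let $A$ be admissible and let $G$ be a finite group generated by reflections of $A$. Then $A^G$ is regular, and*
$$G=G_1\times\dots\times G_h,\qquad V=V^G\oplus V_1\oplus\dots\oplus V_h.$$
*Here $G_i$ acts trivially on $V_j$ for $j\neq i$. It acts on $V_i$ as an irreducible complex reflection group or as a group $\mu(G(m,p,r))$.*

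*The subalgebra $P_i$ generated by $V_i$ is $S(V_i)$ or $S_{-1}(V_i)$ respectively. For a suitable graded subspace $D\subseteq A^G$, multiplication gives an isomorphism of graded $G$-modules $P_1\otimes\dots\otimes P_h\otimes D\to A$. Consequently*
$$H_{A^G}(t)=H_A(t)\prod_j\frac{1-t}{1-t^{d_j}},$$
*where the $d_j$ are the classical degrees of the factors, with $\mu(G(m,p,r))$ assigned the degrees of $G(m,p,r)$.*

Under the hypothesis of Theorem A(3), in particular for CM quantum polynomial rings, this describes every group with a regular fixed ring.

**Theorem C.** *Let $\Gamma$ be a dual reflection group for an admissible algebra $A$. Put $\Sigma=\{s\ne1:V\cap A^{(s)}\neq0\}$. Let $|\gamma|$ be the length of a shortest positive word in $\Sigma$ representing $\gamma$, and put $m_s=1+|s^{-1}|$.*

1. *We have $\sum_\gamma t^{|\gamma|}=\prod_{s\in\Sigma}(1+t+\dots+t^{m_s-1})$.*
2. *The group $\Gamma$ acts simply transitively on $\bigoplus_s\mathbb Z/m_s$ by affine maps whose linear parts permute coordinates with equal moduli. In particular $\Gamma$ is solvable.*
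3. *If $V\cap A^{(1)}=0$, then $A$ is a twisted monoid algebra of the structure monoid of an involutive nondegenerate solution of the Yang–Baxter equation. In particular $A$ has binomial quadratic relations.*

*Conversely, every group with an action as in (2), for any finite list of moduli at least $2$, is a dual reflection group for an admissible algebra.*

Part (3) proves [BR, Conjecture 5.5] for admissible algebras. The converse is the construction of [De, Cr], with unequal moduli allowed.

**Corollary D.** *A quasi-reflection of an admissible algebra has nontrivial homological determinant. Hence, if $n\geq2$ and a finite group $G$ of graded automorphisms has trivial homological determinant, the Auslander map $A\#G\to\operatorname{End}_{A^G}(A)$ is an isomorphism.*

This proves [LZ, Conjecture 1.3] for admissible algebras. The Auslander isomorphism was known in the Koszul CM case and in the PI case; see [LZ].

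**What is not proved.** We do not prove the converse in Theorem A for all regular domains. Theorem 3.1 reduces it to cyclic groups generated by a quasi-reflection. For admissible algebras, what remains is exactly the vanishing of the integer $a$ in Proposition 5.1. Theorems B and C use the CM hypothesis.

## 2. Preliminaries

Let $A$ be a regular domain with division ring of fractions $Q$. Every element of $Q\setminus k$ is transcendental over $k$. Modules are graded right modules unless stated otherwise, and homomorphisms may shift degrees. We regard the algebraic numbers in $k$ as complex numbers. Limits are taken as $t\to1^-$.

We use three standard facts.

**(F1)** For $g$ of finite order, $\operatorname{Tr}(g,t)=1/e_g(t)$, where $e_g$ is a polynomial whose roots are roots of unity. Its degree is that of $e_1=1/H_A$, and the ratio of the leading coefficients of $e_g$ and $e_1$ is $\operatorname{hdet}g$. At $t=1$, the polynomial $e_1$ vanishes to order $n$, and $e_g$ vanishes to smaller order if $g\neq1$. See [KKZ1, Lemmas 1.6 and 1.7, Proposition 1.8, (1.8.1)].

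**(F2)** For finite $G$, the ring $A^G$ is noetherian, $A$ is finite over it, and $H_{A^G}=|G|^{-1}\sum_g\operatorname{Tr}(g,t)$. The following are equivalent: $A^G$ has finite global dimension; $A^G$ is regular; $A$ is free over $A^G$. See [KKZ1, Lemmas 1.10 and 1.11].

**(F3)** For a finitely generated module $M\ne0$, a finite free resolution gives $H_M=q_MH_A$ with $q_M\in\mathbb Z[t^{\pm1}]$. By [SZ, Corollary 2.2], $q_M$ vanishes at $1$ to order $c=n-\operatorname{GKdim}M$, the *codimension* of $M$. The *multiplicity* $\lim q_M/(1-t)^c$ is a positive integer.

Call a finitely generated module $M$ **$c$-linear** if $\operatorname{pd}M\le c$ and $H_M=(1-t)^cH_A$. For example, $A/xA$ is $1$-linear for $0\ne x\in V$.

**Lemma 2.1.** *Let $A$ be CM and let $M$ be $c$-linear. Every nonzero submodule $N\subseteq M$ satisfies $\lim H_N/H_M=1$. Every nonzero homomorphism between $c$-linear modules is injective. In particular $\operatorname{End}_A(M)$ is a domain, and a $c$-linear factor ring of $A$ is a domain.*

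*Proof.* If $N$ had codimension greater than $c$, then $\operatorname{Ext}^i(N,A)=0$ for $i\le c$. Dimension shifting along a free resolution of $M$ would give $\operatorname{Hom}(N,M)=0$. So $N$ has codimension $c$, and its multiplicity is a positive integer at most $1$. This proves the first assertion. It follows that the kernel and image of a homomorphism cannot both be nonzero. ∎

## 3. A gluing theorem

The following is a version of Chevalley's argument [Ch], in the homological form given for polynomial rings by Smith [Sm]. It needs no information about how different reflections interact.

**Theorem 3.1.** *Let a semisimple Hopf algebra $H$ act on a connected graded algebra $A$, preserving degree. Suppose that $H$ is generated as an algebra by Hopf subalgebras $H_i$, and that $A$ is a free right $A^{H_i}$-module for every $i$. Then $A$ is a free right $A^H$-module.*

*Proof.* Put $B=A^H$ and $B_i=A^{H_i}$. Let $\Lambda$ and $\Lambda_i$ be the idempotent integrals of $H$ and $H_i$. The algebra $H$ acts on $A$ by right $B$-linear maps, so it acts on the nonnegatively graded space
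$$T=\operatorname{Tor}_1^B(A,k).$$
It suffices to prove $T=0$. Suppose otherwise, and let $T_d$ be its lowest nonzero component.

We have $A=B_i\oplus(1-\Lambda_i)A$ as right $B_i$-modules. The second summand is projective and lives in positive degrees. It is therefore a direct sum of modules $B_i(-j)$ with $j>0$.

Restrict to $B$ and apply $\operatorname{Tor}_1^B(-,k)$. This shows that $(1-\Lambda_i)T$ is a direct sum of spaces $(\Lambda_iT)(-j)$ with $j>0$. Hence $(1-\Lambda_i)T_d=0$.

So every $H_i$ acts on $T_d$ by the counit, and therefore so does $H$. It follows that
$$T_d\subseteq\Lambda T=\operatorname{Tor}_1^B(B,k)=0,$$
a contradiction. ∎

**Proof of Theorem A(2).** If $g$ is a quasi-reflection of a quantum polynomial ring, then $A^{\langle g\rangle}$ has finite global dimension [KKZ2, Theorem 0.3]. Apply (F2) and Theorem 3.1 to $H=kG$ and the subalgebras $k\langle g\rangle$. ∎

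**Proof of Theorem A(1).** We use the classical comparison of Laurent coefficients (compare [KKZ1, Theorem 2.4]). Let $R\subseteq G$ be the subgroup generated by the quasi-reflections. The $A^G$-module $A^R$ is a summand of $A$, so it is free. Thus $H_{A^R}=P(t)H_{A^G}$ with $P\in\mathbb N[t]$ and $P(0)=1$. By (F1) and (F2),
$$\bigl(|G|-|R|P(t)\bigr)H_{A^G}=\sum_{g\notin R}\operatorname{Tr}(g,t)$$
has a pole of order at most $n-2$ at $1$, whereas $H_{A^G}$ has a pole of order $n$. So $P(1)=|G|/|R|$ and $P'(1)=0$. The second equation forces $P=1$, and then $G=R$. ∎

## 4. Dual reflection groups

A monoid $\mathcal S$ generated by $x_1,\dots,x_N$ is *of I-type* if there is a bijection $\pi:\mathcal S\to\mathbb N^N$ with $\pi(1)=0$ such that, for every $u\in\mathcal S$, the vectors $\pi(ux_j)-\pi(u)$ form the standard basis in some order.

By Gateva-Ivanova and Van den Bergh [GV], these are the structure monoids of the finite involutive nondegenerate solutions of the Yang–Baxter equation. Their twisted monoid algebras are Koszul CM quantum polynomial rings of dimension $N$; see also [Cr, Theorem 1.1].

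We now prove Theorem C. Put $B=A^{(1)}$. By [KKZ3, Theorem 3.5], there are homogeneous elements $f_\gamma$, with $f_1=1$, such that
$$A^{(\gamma)}=f_\gamma B=Bf_\gamma .$$
Write $x_s=f_s$ for $s\in\Sigma$. Since $A$ is a domain generated in degree one, we may take $f_\gamma$ to be a shortest word in the $x_s$ of $\Gamma$-degree $\gamma$. So $\deg f_\gamma=|\gamma|$, and $H_A=P(t)H_B$ with $P=\sum_\gamma t^{|\gamma|}$.

**Step 1: primes.** A *prime* is a homogeneous normal element $p\in B$ of positive degree such that $B/pB$ is a domain. In any factorisation of a prime, one factor is a scalar.

If $p,p'$ are nonproportional primes, write $p'p=pb$. Then $b\in p'B$, so $p$ and $p'$ commute up to a scalar. By the usual unique factorisation argument, the primes modulo scalars freely generate an abelian subgroup of $Q^\times/k^\times$. An element of this subgroup lies in $B$ exactly when its exponents are nonnegative.

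Define $a_{s,\gamma}\in B$ by
$$x_sf_{s^{-1}\gamma}=f_\gamma a_{s,\gamma},\qquad\text{so that}\qquad x_sA\cap A^{(\gamma)}=f_\gamma a_{s,\gamma}B.$$
Put $b_s=a_{s,1}$, which has degree $m_s\geq2$. Since $Bx_s=x_sB$, left multiplication embeds $B/b_sB$ in $\operatorname{End}_A(A/x_sA)$. By Lemma 2.1, $b_s$ is prime.

Because $b_sf_\gamma\in x_sA$, the element $a_{s,\gamma}$ divides the prime $f_\gamma^{-1}b_sf_\gamma$. So it is either a scalar or proportional to this prime. Let $Z_s$ be the set of $\gamma$ for which it is not a scalar. Then
$$m_s|Z_s|=\sum_\gamma\bigl(1+|s^{-1}\gamma|-|\gamma|\bigr)=|\Gamma|.\tag{4.1}$$

**Step 2: an extension of $\Gamma$.** Let $X$ be the finite set of primes among the $a_{s,\gamma}$, modulo scalars. Put $m_p=\deg p$ for $p\in X$. Let $\mathcal G\subseteq Q^\times/k^\times$ be the group generated by the $x_s$.

The group $\mathcal G$ contains all $f_\gamma$ and the group $\langle X\rangle\cong\mathbb Z^X$. Left multiplication by $x_s$ takes the coset $f_\gamma\langle X\rangle$ to $f_{s\gamma}\langle X\rangle$. These cosets are distinct, as one sees by clearing denominators and comparing $\Gamma$-degrees. We obtain an exact sequence
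$$1\to\mathbb Z^X\to\mathcal G\to\Gamma\to1.$$
Conjugation by $\mathcal G$ preserves $B$ and $\langle X\rangle$, so it permutes $X$, preserving degrees. The elements of $\mathcal G$ represented in $A$ form the monoid $\mathcal S=\bigsqcup_\gamma f_\gamma\mathbb N^X$.

**Step 3: a divisibility.** Choose representatives in $A$ for the elements of $\mathcal S$. Their multiplication defines a twisted monoid algebra $R$ of $\mathcal S$ and a homomorphism $R\to A$. The submonoid $\mathbb N^X$ spans a skew polynomial ring $T\subseteq R$.

The algebra $R$ is free over $T$ on the $f_\gamma$. Hence $A\cong R\otimes_TB$ as an $(R,B)$-bimodule, and
$$\operatorname{Tor}^R_i(k,A)\cong\operatorname{Tor}^T_i(k,B).$$
The Koszul resolution over $T$ shows that these spaces are finitely generated over $B$ and vanish for $i>|X|$. It also shows that the alternating sum of their Hilbert series is $H_B\prod_{p\in X}(1-t^{m_p})$.

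They are also right $A$-modules, so by (F3) this sum lies in $\mathbb Z[t^{\pm1}]\,PH_B$. As $P(0)$ and $P(1)$ are nonzero,
$$P(t)\ \text{ divides }\ \prod_{p\in X}(1+t+\dots+t^{m_p-1}).\tag{4.2}$$

**Step 4: equality in (4.2).** The roots of $P$ lie on the unit circle. Therefore
$$\deg P=\frac{2P'(1)}{P(1)}=\frac1{|\Gamma|}\sum_\gamma\deg(f_\gamma f_{\gamma^{-1}}).$$
Let $p=a_{s,\delta}\in X$. If $\delta\gamma\notin Z_s$, then $A^{(\delta\gamma)}\subseteq x_sA$, so
$$f_\delta f_\gamma f_{\gamma^{-1}}\in x_sA\cap A^{(\delta)}=f_\delta pB.$$
By (4.1), $p$ therefore divides $f_\gamma f_{\gamma^{-1}}$ for at least $|\Gamma|(1-1/m_p)$ elements $\gamma$. Summing over $p$ gives $\deg P\ge\sum_p(m_p-1)$.

So the two polynomials in (4.2) are equal. In particular $|\Gamma|=\prod_pm_p$ and $|\Sigma|=|X|$. Call the latter number $N$.

**Step 5: a bijective cocycle.** For $g\in\mathcal G$ with image $\bar g\in\Gamma$, define $c(g,\gamma)\in\mathbb Z^X$ by $gf_\gamma=c(g,\gamma)f_{\bar g\gamma}$. Writing $\mathbb Z^X$ additively, put
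$$\pi(g)=\frac1{|\Gamma|}\sum_\gamma c(g,\gamma)\in\mathbb Q^X.$$
The identity $c(gh,\gamma)=g\cdot c(h,\gamma)+c(g,\bar h\gamma)$ gives $\pi(gh)=\pi(g)+g\cdot\pi(h)$. Also $\pi$ is the identity on $\mathbb Z^X$, and Step 1 gives $\pi(x_s)=b_s/m_s$.

Thus $\mathcal G$ acts on the lattice $L=\bigoplus_p\mathbb Z\,p/m_p$ by $v\mapsto\pi(g)+g\cdot v$. The stabiliser of $0$ meets $\mathbb Z^X$ trivially, so it is finite. It is trivial because $Q^\times/k^\times$ is torsion-free. Hence $\pi$ is injective and induces an injection $\Gamma\to L/\mathbb Z^X$. By Step 4 this is a bijection.

The map $s\mapsto b_s$ is injective, hence a bijection $\Sigma\to X$. This proves (1) and gives the action in (2).

For solvability we use the argument of [ESS]. For each prime number $\ell$, the preimage in $\Gamma$ of the prime-to-$\ell$ part of $L/\mathbb Z^X$ is a Hall $\ell'$-subgroup. By Hall's theorem, $\Gamma$ is solvable.

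**Step 6: the relations.** The map $\pi$ embeds $\mathcal S$ in $\bigoplus_p\mathbb N\,p/m_p\cong\mathbb N^N$, preserving degree. The growth series of $\mathcal S$ is $P/\prod_p(1-t^{m_p})=(1-t)^{-N}$, so this embedding is onto. The cocycle identity now shows that $\mathcal S$ is generated by the $x_s$ and is of I-type.

Suppose that $V\cap B=0$. Then $R\to A$ is surjective, and it is bijective in degree one. The induced algebra map $\operatorname{Ext}_A(k,k)\to\operatorname{Ext}_R(k,k)$ is onto on $\operatorname{Ext}^1$. Since $R$ is Koszul, it is onto in all degrees. Hence
$$\operatorname{GKdim}A=\operatorname{gldim}A\ge N,$$
where the equality is the CM property applied to $k$. A proper graded quotient of the domain $R$ has GK-dimension less than $N$. So $R\cong A$, proving (3).

**The converse.** Given a simply transitive action on $\bigoplus_{i=1}^N\mathbb Z/m_i$, let $\mathcal G\subseteq\mathbb Z^N\rtimes S_N$ be the group of all lifts of elements of $\Gamma$. It acts simply transitively on $\mathbb Z^N$. So $\mathcal S=\{g:g(0)\in\mathbb N^N\}$ is of I-type, and $k\mathcal S$ is admissible. It is graded by $\Gamma$, with identity component the polynomial ring $k[\bigoplus_im_i\mathbb N]$. ∎

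## 5. A single quasi-reflection

In this section $A$ is admissible and $g$ is a quasi-reflection of order $m$. Write $M^{(\chi)}$ for the $\chi$-eigenspace of $g$ on $M$, and call $\chi$ its *weight*. A *root* is an eigenvector in $V$ of weight different from $1$.

For a root $y$ of weight $\eta$, put
$$S_y=A/yA,\qquad\delta_y(\chi)=\lim H_{S_y^{(\chi)}}/H_{S_y}.$$
The limit exists because the ratio is rational and bounded on $(0,1)$. Taking the trace of $g$ on $S_y$ gives
$$\sum_\chi\delta_y(\chi)\chi=(1-\eta)c\neq0,\qquad\text{where }c=\lim\frac{\operatorname{Tr}(g,t)}{(1-t)H_A}.\tag{5.1}$$
In particular $\delta_y$ is not invariant under any nontrivial translation of weights.

Fix a root $x$ of weight $\zeta$, and put $S=S_x$ and $\delta=\delta_x$. For a root $y$, put
$$K_y=\{s\in S:sy=0\}=\operatorname{Hom}_A(S_y,S).$$

**Proposition 5.1.** *The weight $\zeta$ has order $m$, and one of the following holds:*

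- *(I) $V=V^g\oplus kx$;*
- *(II) $m>2$ and $V=V^g\oplus kx\oplus ky$, where $y$ has weight $\zeta^{-1}$.*

*There are integers $a\ge0$ and $0<\kappa<m$ such that, with $\nu=am+\kappa$,*
$$\nu\,\delta(\chi)=\begin{cases}a+1,&\chi\in\{1,\zeta^{-1},\dots,\zeta^{1-\kappa}\},\\ a,&\text{for the other }m\text{-th roots of unity.}\end{cases}$$
*If $\delta(\chi)=0$, then $S^{(\chi)}=0$. The space $K_x$ has weight $1$.*

*In case (II), $\kappa=m/2$, the space $K_y$ has weight $-\zeta$, the module $S_y$ embeds in $S$, and $\delta_y$ is a translate of $\delta$.*

*Proof.* **Step 1: embeddings.** Let $y$ be a root of weight $\eta$. Choose $\chi$ with $\delta(\chi)>\delta(\chi\eta)$. Right multiplication by $y$ maps $S^{(\chi)}$ to $S^{(\chi\eta)}$. So $H_{K_y}\ge H_{S^{(\chi)}}-t^{-1}H_{S^{(\chi\eta)}}$ coefficientwise, and
$$\liminf H_{K_y}/H_S>0.\tag{5.2}$$
By Lemma 2.1, $K_y$ meets every nonzero submodule of $S$. Therefore $S_y$ embeds in every nonzero submodule of $S$.

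A nonzero homogeneous element of $K_y$ of weight $\alpha$ gives an embedding $S_y\to S$. By Lemma 2.1 and (5.1),
$$\delta(\alpha\chi)=\delta_y(\chi)\ \text{ for all }\chi,\qquad 1-\zeta=\alpha(1-\eta).\tag{5.3}$$
Taking absolute values gives $\eta=\zeta^{\pm1}$. Moreover $\alpha=1$ if $\eta=\zeta$, and $\alpha=-\zeta$ if $\eta=\zeta^{-1}$. Since $V$ generates $A$, the order of $\zeta$ is $m$.

**Step 2: the annihilator.** The domain $E=\operatorname{End}_A(S)=K_x$ has polynomial growth, so it is an Ore domain. Let $\Delta$ be its division ring of fractions. By Lemma 2.1, $S$ is a torsion-free left $E$-module. By (5.2) with $y=x$, its rank $\nu$ is finite.

Choose homogeneous $s_1,\dots,s_\nu\in S$ forming a basis of $\Delta\otimes_ES$. An element of $A$ that kills every $s_i$ kills $S$. So, with $I=\operatorname{ann}_AS$, the module $A/I$ embeds in a sum of $\nu$ shifts of $S$. In particular $I\ne0$.

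**Step 3: multiplicity one.** Choose a nonzero homogeneous $u\in I$. By Step 1, $I$ kills every $S_y$, so $u\in yA$ for every root $y$.

Suppose that $y,y'$ are independent roots of the same weight, and put $\theta=y^{-1}y'\in Q\setminus k$. For all $\beta\in k$,
$$(\theta+\beta)^{-1}y^{-1}u=(y'+\beta y)^{-1}u\in A_{\deg u-1}.$$
Since $\theta$ is transcendental, the elements $(\theta+\beta)^{-1}$ are linearly independent. This contradicts $\dim A_{\deg u-1}<\infty$. So (I) or (II) holds.

**Step 4: densities are ranks.** As $E$ has weight $1$, each $S^{(\chi)}$ is an $E$-submodule. Let $\nu_\chi$ be its rank. We claim that $\delta(\chi)=\nu_\chi/\nu$.

Choose a nonzero submodule of $A/I$ on which as many as possible of the $\nu$ coordinate maps to $S$ vanish. Any remaining coordinate map is injective on it. By Step 1, this submodule contains a copy of $S$. The image of $1\in S$ gives a homogeneous $w\in A\setminus I$ with $wx\in I$.

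For homogeneous $b\in A$, the map $s\mapsto sbw$ is then an $E$-linear map $S\to K_x=E$. The common kernel of these maps is an $A$-submodule killed by $w$. It is zero, since otherwise it would contain a copy of $S$ and $w$ would lie in $I$.

These maps therefore span the dual of $\Delta\otimes_ES$. Hence $S^{(\chi)}$ embeds in a graded free $E$-module of rank $\nu_\chi$. It also contains one. So $\lim H_{S^{(\chi)}}/H_E=\nu_\chi$, which proves the claim. If $\nu_\chi=0$, then $S^{(\chi)}=0$ by torsion-freeness.

**Step 5: the ranks.** Right multiplication by $x$ on $\Delta\otimes_ES$ multiplies weights by $\zeta$. Its kernel is one-dimensional and has weight $1$. Thus
$$\nu_\zeta\le\nu_{\zeta^2}\le\dots\le\nu_{\zeta^m}\le\nu_\zeta+1.$$
Since $\delta$ is not constant, it has the stated form.

In case (II), apply this to $y$ as well. The larger value of $\delta_y$ is taken on a set $\{1,\zeta,\dots,\zeta^{\kappa'-1}\}$. By (5.3), $\kappa'=\kappa$ and $-\zeta=\zeta^{1-\kappa}$. Hence $\kappa=m/2$. ∎

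Taking the trace of $g^j$ on $S$ now gives, whenever $\xi=\zeta^j\neq1$,
$$\lim\frac{\operatorname{Tr}(g^j,t)}{(1-t)H_A}=\frac{1-\xi^{-\kappa}}{\nu(1-\xi)(1-\xi^{-1})}.\tag{5.4}$$

**Proof of Corollary D.** Write
$$e_1=(1-t)^n\prod_i(1-\omega_it),\qquad e_g=(1-t)^{n-1}\prod_j(1-\omega'_jt).$$
Then $c=\prod_i(1-\omega_i)/\prod_j(1-\omega_j')$. By (F1), there is one more $\omega'_j$ than there are $\omega_i$, and $\operatorname{hdet}g=\prod\omega'_j/\prod\omega_i$. Hence $\bar c=-c\operatorname{hdet}g$.

On the other hand, (5.4) gives $\bar c=-c\,\zeta^\kappa$. So $\operatorname{hdet}g=\zeta^\kappa\ne1$.

A group with trivial homological determinant thus contains no quasi-reflections. For such groups acting on CM regular algebras with $n\ge2$, the Auslander map is an isomorphism by [LZ, Corollary 3.9]. ∎

The next theorem extends the description of quasi-reflections of quantum polynomial rings in [KKZ1, Theorem 3.1] to admissible algebras.

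**Theorem 5.2.** *Put $B=A^{\langle g\rangle}$. The following are equivalent:*

1. *$B$ is regular.*
2. *$g$ is a reflection.*
3. *$a=0$.*
4. *$g$ is of one of the following types.*
   - ***Ordinary:*** *case (I) holds, $x$ is normal, and $A=\bigoplus_{j=0}^{m-1}x^jB$.*
   - ***Mystic:*** *case (II) holds, $m=4$, and after rescaling $y$ we have $x^2=y^2=:z$ and $A=B\oplus xB\oplus yB\oplus zB$.*

*Proof.* The implications (4)⇒(1) and (4)⇒(2) follow from (F2) and the displayed decompositions.

(1)⇒(3). By the result of [KKZ3] quoted in §4, $A^{(\zeta)}=xB$. So $S^{(\zeta)}=0$ and $a=0$.

(2)⇒(3). Here $c=1/(1-\lambda)$, and $\lambda$ is a root of unity by (F1). By (5.4),
$$\nu(1-\zeta)(1-\zeta^{-1})=(1-\zeta^{-\kappa})(1-\lambda).$$
Some Galois conjugate of the nonzero algebraic integer $1-\zeta$ has modulus at least $1$, so $\nu\le4$. If $m\le3$, then $|1-\zeta|^2\ge3$, so $\nu=1$. In all cases $\nu\le m$, which forces $a=0$.

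(3)⇒(4). In case (I), $S^{(\zeta)}=0$, so $S^{(1)}$ is stable under right multiplication by $V$. Hence $S=S^{(1)}$, and $A^{(\zeta^j)}=x^jB$ for $0\le j<m$. In particular $V^gx\subseteq xV^g$. Equality holds by dimension, so $x$ is normal.

In case (II), $\kappa=m/2$ gives $A^{(\zeta^j)}=x^jB$ for $0\le j\le m/2$. Symmetrically, $A^{(\zeta^{-j})}=y^jB$ in the same range. So $A$ is free over $B$, and $B$ is regular. Apply Theorem C(1) to the grading by weights. Here $\Sigma=\{\zeta,\zeta^{-1}\}$ and both $m_s$ equal $2$. Hence $m=4$, and $x^2B=y^2B$. ∎

**Proof of Theorem A(3).** By Theorems 3.1 and 5.2, it suffices to show that $a=0$ for every quasi-reflection $g$.

Since $0<\kappa<m$, there is a prime $\ell$ with $v_\ell(\kappa)<v_\ell(m)$. Let $m'$ be the prime-to-$\ell$ part of $m$, and put $h=g^{m'}$ and $\xi=\zeta^{m'}$. Then $\xi$ has $\ell$-power order and $\xi^\kappa\neq1$. By (5.4), $h$ is a quasi-reflection. Write $e_1=(1-t)^n\prod(1-\omega_it)$ and $e_h=(1-t)^{n-1}\prod(1-\omega'_jt)$. Then (5.4) reads
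$$\nu(1-\xi)(1-\xi^{-1})\prod_i(1-\omega_i)=(1-\xi^{-\kappa})\prod_j(1-\omega'_j).\tag{5.5}$$

As $h$ has $\ell$-power order, $\operatorname{Tr}(h,t)\equiv H_A$ modulo a prime above $\ell$. Hence $e_h\equiv e_1$ modulo this prime. Two roots of unity are congruent modulo it exactly when their ratio has $\ell$-power order.

Let $p\ne\ell$ be a prime, and let $\omega\neq1$ have $p$-power order. By the hypothesis on $H_A$, every $\omega_i$ congruent to $\omega$ equals $\omega$. So $\omega$ occurs among the $\omega'_j$ at most as often as among the $\omega_i$.

Fix a valuation $v_p$ above $p$. For a root of unity $\rho\neq1$, the value $v_p(1-\rho)$ is positive if $\rho$ has $p$-power order, and is zero otherwise. So (5.5) gives $v_p(\nu)\le0$.

Thus $\nu$ is a power of $\ell$. But $v_\ell(\nu)=v_\ell(am+\kappa)=v_\ell(\kappa)$. Hence $\nu\le\kappa$ and $a=0$. ∎

## 6. The classification

Let $A$ be admissible. For a reflection $g$, put $W_g=(1-g)V$.

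For a mystic reflection $s$ we use the notation $x,y,z,B$ of Theorem 5.2, with $sx=ix$ and $sy=-iy$. Then $W_s=kx+ky$. Comparing Hilbert series gives $Bx=xB$ and $By=yB$. Hence $z$ is normal and $VW_s=W_sV$.

Call a subspace $U\subseteq V$ *good* if $UA=AU$ and $A/UA$ is $(\dim U)$-linear. The zero subspace is good. If $U$ is good, then $A/UA$ is a domain by Lemma 2.1.

**Lemma 6.1.** *Let $U$ be good and put $\bar A=A/UA$.*

1. *If $v\in V\setminus U$ is normal in $\bar A$, then $U+kv$ is good.*
2. *If $s$ is mystic and $U\subseteq V^s$, then $U+W_s$ is good. Moreover $xy$ and $yx$ are linearly independent in $\bar A$, and $x\bar A\cap y\bar A=z\bar A$.*

*Proof.* Part (1) holds because $\bar A$ is a domain.

For (2), suppose $yx=qxy$ in $\bar A$. Choosing $\alpha$ with $\alpha^2q=1$ gives $(x+\alpha y)(x-\alpha qy)=0$, which is impossible. So $xy$ and $yx$ are independent.

The weight spaces of $\bar A$ are $\bar B,x\bar B,y\bar B,z\bar B$. This gives $x\bar A\cap y\bar A=z\bar A$ in weights $\pm i$ and $-1$. In weight $1$ the intersection is $xy\bar B\cap yx\bar B$.

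Since $yx\cdot x=zy\in x\bar A$, left multiplication by $yx$ is an endomorphism of the $(\dim U+1)$-linear module $\bar A/x\bar A$. It is nonzero, hence injective. So if $b\in\bar B$ and $yxb\in x\bar A$, then $b\in xy\bar B$ and $yxb\in z^2\bar B$. This proves the intersection formula.

The formula gives an exact sequence
$$0\to\bar A(-2)\to\bar A(-1)^2\to\bar A\to\bar A/W_s\bar A\to0,$$
so $U+W_s$ is good. ∎

We record three consequences.

**(a)** Two normal elements $u,u'\in V$ commute up to a scalar. Indeed, suppose they are independent and write $uu'=u'v$. Since $A/uA$ is a domain, $v\in ku$.

**(b)** For $s$ mystic, the only $v\in V$ with $v^2\in kz$ are the multiples of $x$ and of $y$. Indeed, $v\in W_s$ because $A/W_sA$ is a domain, and
$$(\alpha x+\beta y)^2=(\alpha^2+\beta^2)z+\alpha\beta(xy+yx).$$

**(c)** Put $b_\pm=x\pm y$. The only quadratic relation on $W_s$ is $b_+b_-+b_-b_+=0$. So $kb_+,kb_-$ is the only pair of distinct lines in $W_s$ that commute up to a scalar. We call these lines, and their nonzero vectors, the **axes** of $s$. They depend only on $W_s$. The map $s$ interchanges them and has determinant $1$.

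**Lemma 6.2.** *If $s$ is mystic and $u$ is a homogeneous normal element of degree at most $2$, then $s^2u=\pm u$.*

*Proof.* We may assume $u\notin kz$. Define the automorphism $\tau$ by $bu=u\tau(b)$, and let $S=A/xA$. Since $A/yA$ embeds in $S$, we have $\operatorname{ann}S\subseteq xA\cap yA=zA$. Equality holds because $z$ is normal.

The kernel and image of right multiplication by $u$ on $S$ are submodules, and the image is nonzero. By Lemma 2.1 the kernel is zero. From $S\tau^{-1}(z)u=Suz=0$ we get $\tau^{-1}(z)\in kz$. By (b), $\tau$ permutes the lines $kx$ and $ky$.

Write $u=u_++u_-$ with $s^2u_\pm=\pm u_\pm$. The relations $xu=u\tau(x)$ and $yu=u\tau(y)$ hold for $u_+$ and $u_-$ separately. By Proposition 5.1, $S=S^{(1)}\oplus S^{(-i)}$, right multiplication by $x$ is injective on $S^{(-i)}$, and right multiplication by $y$ is injective on $S^{(1)}$.

If $\tau$ fixes both lines, then $u_-x\in xA$, so $u_-\in xA$. Symmetrically $u_-\in yA$. Thus $u_-\in kz$, and $s^2z=z$ forces $u_-=0$.

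If $\tau$ interchanges the lines, then $u_+y\in xA$, so $u_+\in xA$. Symmetrically $u_+\in yA$, so $u_+\in kz$. Since $xz$ is not proportional to $zy$, we get $u_+=0$. ∎

Now let $G$ be a finite group generated by reflections. An *axis* will mean an axis of some mystic reflection in $G$.

Call reflections $g,g'\in G$ *orthogonal* if $g$ fixes $W_{g'}$ pointwise. This relation is symmetric. Indeed, $W_{g'}$ then has a $\langle g,g'\rangle$-stable complement, which must be $V^{g'}$, so $W_g\subseteq V^{g'}$. Orthogonal reflections commute.

**Lemma 6.3.** *The axes are linearly independent. A mystic reflection fixes pointwise every axis other than its own two. An ordinary reflection $g$ fixes pointwise every axis other than $W_g$.*

*Proof.* Let $s,s'$ be mystic, with planes $W,W'$. By Lemma 6.2, $s^2z'=\pm z'$. By (b), $s^2$ preserves $W'$. So
$$W'=(W'\cap W)\oplus(W'\cap V^s).$$
If $W'=W$, the two reflections have the same axes. If $W'\subseteq V^s$, then $s$ fixes the axes of $s'$.

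Otherwise $W'\cap W=kb$ and $W'\cap V^s=kv$. The axes of $s'$ anticommute and have linearly dependent images in the domain $A/WA$. So one of them lies in $W$, that is, $b$ is an axis of $s'$. By symmetry it is an axis of $s$.

Write the other axis of $s'$ as $v+\beta b$. Then $vb+bv+2\beta b^2=0$. Taking the $s^2$-invariant part gives $\beta=0$. This proves the assertion about mystic reflections.

Applying $1-s$ to a linear relation among axes now shows that the coefficients of the two axes of $s$ vanish. So the axes are independent.

Finally, let $g$ be ordinary with root $u$, and let $s$ be mystic. By Lemma 6.2, $u\in V^s$ or $u\in W_s$. In the first case $g$ and $s$ are orthogonal.

In the second case $u$ is not proportional to $x$ or $y$, since $yx\notin xA$ and $xy\notin yA$. So $u$ and $su$ are independent normal elements. By (a) and (c), $u$ is an axis of $s$. The automorphism $g$ preserves $W_s$ and $ku$, so it preserves the other axis, on which its eigenvalue must be $1$. ∎

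**Proof of Theorem B.** The ring $A^G$ is regular by Theorems 5.2 and 3.1.

*The factors.* Join two reflections of $G$ if they are not orthogonal. Let $G_i$ be the group generated by the $i$-th connected component, and let $V_i$ be the sum of its spaces $W_g$. The groups $G_i$ commute, and $G_i$ fixes $V_j$ pointwise for $j\ne i$. Complete reducibility gives the stated decompositions of $V$ and $G$. Also $VV_i=V_iV$.

*Components without mystic reflections.* Here $G_i$ is a complex reflection group on $V_i$, and it is irreducible because the component is connected.

Let $v$ be the root of a reflection in this component. By (a), every normal element of $V$ is an eigenvector for conjugation by $v$. Suppose $u,u'$ are independent roots of non-orthogonal reflections $g,g'$. Then $u$, $u'$ and $gu'$ are three pairwise independent normal elements in a plane, so their eigenvalues agree.

By connectedness, conjugation by $v$ is a scalar on $V_i$. It fixes $v$, so the scalar is $1$. Hence $P_i$ is a quotient of $S(V_i)$.

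*Components with a mystic reflection.* By Lemma 6.3, an ordinary reflection whose root is not an axis fixes every axis. So it is not in such a component. Therefore $V_i$ has a basis of axes $b_1,\dots,b_r$. In this basis the reflections of the component have the forms
$$t_j^{(\zeta)}:\ b_j\mapsto\zeta b_j,\qquad\qquad\sigma_{jl}^{(\epsilon)}:\ b_j\mapsto\epsilon^{-1}b_l,\quad b_l\mapsto-\epsilon b_j,$$
with the other basis vectors fixed.

By connectedness, $G_i$ induces the full symmetric group on these axes. So any two of them are the axes of a mystic reflection, and they anticommute. Hence $P_i$ is a quotient of $S_{-1}(V_i)$.

Rescale the basis so that all $\sigma_{j,j+1}^{(1)}$ lie in $G_i$. Consider the finite groups
$$C=\{\epsilon:t_1^{(\epsilon^{-1})}t_2^{(\epsilon)}\in G_i\},\qquad C'=\{\zeta:t_1^{(\zeta)}\in G_i\}.$$
Conjugation shows that they do not depend on the chosen indices and that $C'\subseteq C$. Squaring $\sigma_{12}^{(1)}$ shows that $-1\in C$. Write $|C|=m$ and $|C'|=m/p$; then $m$ is even.

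The group $G_i$ contains the $\sigma_{j,j+1}^{(1)}$ and the diagonal subgroup of $\mu(G(m,p,r))$. These generate $\mu(G(m,p,r))$ [BBJM, Theorem 2.3].

Conversely, $\sigma_{jl}^{(\epsilon)}=\sigma_{jl}^{(1)}t_j^{(\epsilon^{-1})}t_l^{(\epsilon)}$, so $\sigma_{jl}^{(\epsilon)}\in G_i$ forces $\epsilon\in C$. Thus every generator of $G_i$ lies in $\mu(G(m,p,r))$, and the two groups are equal.

*The tensor decomposition.* The subspace $U=\bigoplus_iV_i$ is good. To see this, apply Lemma 6.1 to one component at a time. For an ordinary component, adjoin a basis of roots. For a mystic component, adjoin $kb_1+kb_2$ and then the remaining $b_j$. Each of these is normal in the preceding quotient, because $V(kb_1+kb_j)=(kb_1+kb_j)V$.

The group $G$ acts trivially on $A/UA$. So there is a graded subspace $D\subseteq A^G$ with $A=D\oplus UA$. It satisfies $H_D=(1-t)^{\dim U}H_A$ and $A=\sum_jU^jD$.

For $j\ne i$, the space $V_jV_i$ lies in $V_iV$ and has no nonzero $G_j$-invariants. Therefore it lies in $V_iV_j$. It follows that $A=P_1\cdots P_hD$.

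Let $\tilde P_i$ be $S(V_i)$ or $S_{-1}(V_i)$, as appropriate. We have obtained a surjection of graded $G$-modules
$$\tilde P_1\otimes\dots\otimes\tilde P_h\otimes D\to A.$$
Both sides have Hilbert series $H_A$. So it is an isomorphism, and $P_i=\tilde P_i$.

Finally, take $G$-invariants. The Hilbert series formula follows from the classical theorem [ST, Ch] and from the fact that $S_{-1}(k^r)^{\mu(G(m,p,r))}$ and $S(k^r)^{G(m,p,r)}$ have the same Hilbert series [BB2]. ∎
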